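\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[T1]{fontenc}
\usepackage{combelow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{openquestion}[theorem]{Open Question}

\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\I}{I}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Endpoint trace inequalities for constrained measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the endpoint trace inequality
$$
\int_{\R^d} |K*F| \;d\nu \leq C |F|(\R^d)\|\nu\|_{\mathcal M^{k}(\R^d)}
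$$
for vector measures $F$ that solve a first order system $\A F=0$. Here $k<d$ is the least dimension of a solution, and $K$ is a smooth kernel, homogeneous of order $-k$, that satisfies a cancellation condition on $k$-planes. The condition holds for all odd kernels, and it is necessary when $\A$ has constant rank. For solenoidal charges this settles, in a corrected form, a conjecture of Rai\cb{t}\u{a}, Spector, and Stolyarov. The result extends to systems of any order with trivial $k$-wave cone.
\end{abstract}

\maketitle

\section{Introduction}
The trace inequality of V. Maz'ya \cite{Mazya} and of N. Meyers and W.P. Ziemer \cite{MZ} controls a function of bounded variation on every set of codimension one. In the form given to it by D. Adams \cite{Adams}, it reads
\begin{align}\label{mmz}
\int_0^\infty \Ha^{d-1}_\infty(\{\M u>t\})\;dt\leq C_1|Du|(\R^d),
\end{align}
where $\M$ is the Hardy--Littlewood maximal operator and $\Ha^{k}_\infty$ is the Hausdorff content. Now $u$ is the convolution of the curl free measure $Du$ with a multiple of $x/|x|^d$. Thus the number $d-1$ plays three roles in \eqref{mmz}: it is the dimension of the trace, the order of the singularity of the kernel, and the least dimension of a curl free measure. This coincidence makes \eqref{mmz} an endpoint estimate. It depends on cancellation in the kernel, and is false for the kernel $|x|^{1-d}$.

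B. Rai\cb{t}\u{a}, D. Spector, and D. Stolyarov \cite{RSS} asked what becomes of \eqref{mmz} under other constraints. For divergence free measures, whose least dimension is one, they proved that the Riesz potentials satisfy
\begin{align}\label{rss}
\int_{\R^d}|\I_\alpha F|\;d\nu\leq C_2\|\nu\|_{\mathcal M^{d-\alpha}}|F|(\R^d),\qquad \|\nu\|_{\mathcal M^{\beta}}:=\sup_{x,r}\frac{\nu(B(x,r))}{r^\beta},
\end{align}
when $\alpha\in(d-1,d]$, and that this fails for $\alpha=d-1$. They conjectured that the endpoint inequality holds for an operator
\begin{align*}
K[F]:=\sum_j K_j*F_j,
\end{align*}
with kernels homogeneous of order $-1$, precisely when $\sum_jK_j(\xi)\xi_j=0$. They also suggested that a suitable cancellation should restore the endpoint for other constraints.

There is evidence for this in several directions. For traces of dimension zero, that is, for $L^\infty$ estimates, the relevant condition is Rai\cb{t}\u{a}'s weak cancellation \cite{Raita}. In codimension one, F. Gmeineder, Rai\cb{t}\u{a}, and J. Van Schaftingen \cite{GRVS} characterized the first order operators that admit traces on hyperplanes. Spector and Stolyarov \cite{SS} proved the solenoidal endpoint for a fractional maximal function, and Stolyarov \cite{StolyarovTrace} studied endpoint traces in a martingale model. More recently, G. De Philippis, L. Gennaioli, A. Pigati, and F. Rindler \cite{DGPR} obtained scale invariant bounds on thin sets for solutions of first order systems whose polar stays in a convex set away from the wave cone. To our knowledge, no endpoint estimate for singular kernels was available in an intermediate dimension. One obstacle is that \eqref{mmz} rests on the coarea formula and \eqref{rss} on Smirnov's decomposition into curves \cite{Smirnov}, while in general nothing of the kind exists: a normal current may have purely unrectifiable support \cite{Schioppa}.

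In this paper we prove the endpoint inequality in every codimension and identify the cancellation it requires. Let $\A=\sum_{|\beta|=m}A_\beta\partial^\beta$, $m\geq1$, be an operator with constant real coefficients acting on $\R^N$-valued functions, and let $A(\xi)=\sum A_\beta\xi^\beta$ be its symbol. Fix an integer $1\leq k\leq d-1$. We assume that
\begin{equation}\label{wave}
\begin{gathered}
\text{for every $a\in\R^N\setminus\{0\}$ there is a $k$-dimensional subspace $W$}\\
\text{such that $A(\xi)a\neq0$ for all $\xi\in W\setminus\{0\}$.}
\end{gathered}
\end{equation}
In the terminology of A. Arroyo-Rabasa, De Philippis, J. Hirsch, and Rindler \cite{ADHR}, the $k$-wave cone of $\A$ is trivial. If $\A$ has order one, then $\{\xi:A(\xi)a=0\}$ is a subspace. Consequently \eqref{wave} holds exactly for $k\leq\kappa$, where $\kappa$ is the least dimension of a subspace $V$ that carries a non-zero flat solution $a\Ha^{\kappa}|_V$. This number is also the least Hausdorff dimension of a locally finite solution \cite{AR,ADHR}. Thus for first order systems, \eqref{wave} is no restriction at the critical dimension.

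Let $K\colon\R^d\setminus\{0\}\to\R^N$ be $C^\infty$ and positively homogeneous of order $-k$. For $a\in\R^N$ and a $k$-dimensional subspace $V$, define
\begin{align*}
c(a,V):=\int_{V\cap S^{d-1}}K\cdot a\;d\Ha^{k-1},\qquad e(a,V):=\max_{\xi\in V^\perp\cap S^{d-1}}|A(\xi)a|.
\end{align*}
The first quantity is the coefficient of the logarithmic singularity of $K[a\Ha^k|_V]$ on $V$. The second vanishes exactly when $a\Ha^k|_V$ is annihilated by $\A$. Our cancellation condition is that for some constant $C_3$,
\begin{align}\label{cancel}
|c(a,V)|\leq C_3\,e(a,V)\qquad\text{for all $a$ and $V$.}
\end{align}
The main result of the paper is

\begin{theorem}\label{content}
Assume \eqref{wave} and \eqref{cancel}. There exists a constant $C_4=C_4(\A,K)>0$ such that
\begin{align*}
\int_0^\infty\Ha^k_\infty(\{\M(K[F])>t\})\;dt\leq C_4|F|(\R^d)
\end{align*}
for all $F\in M_b(\R^d;\R^N)$ such that $\A F=0$.
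\end{theorem}

Adams \cite{Adams} proved that for lower semicontinuous $g\geq0$,
\begin{align}\label{duality}
\int_0^\infty\Ha^k_\infty(\{g>t\})\;dt\asymp\sup\Big\{\int g\;d\nu\;\Big|\;\|\nu\|_{\mathcal M^k}\leq1\Big\},
\end{align}
and that $\M$ is bounded with respect to the left-hand side, since $k<d$. By \eqref{duality}, an equivalent statement is

\begin{theorem}\label{trace}
Assume \eqref{wave} and \eqref{cancel}. There exists a constant $C_5=C_5(\A,K)>0$ such that
\begin{align}\label{main}
\int_{\R^d}\M(K[F])\;d\nu\leq C_5\|\nu\|_{\mathcal M^k}|F|(\R^d)
\end{align}
for all measures $\nu\geq0$ and all $F\in M_b(\R^d;\R^N)$ such that $\A F=0$.
\end{theorem}

The maximal function dominates the precise representative of $K[F]$, and so gives a meaning to its trace. Odd kernels have $c=0$. In particular, \eqref{main} always holds for $R_j\I_{d-k}F$, where $R_j$ is a Riesz transform. For the curl this recovers \eqref{mmz}. It also implies \eqref{rss} for $\alpha\in(d-k,d)$, because $|\I_\alpha F|\leq C\I_{\alpha-d+k}|R\I_{d-k}F|$ and $\I_{\alpha-d+k}$ maps $\mathcal M^{d-\alpha}$ to $\mathcal M^k$.

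The cancellation condition cannot be weakened.

\begin{theorem}\label{necessity}
Suppose that the rank of $A(\xi)$ is constant on $\R^d\setminus\{0\}$. If \eqref{main} holds for all Schwartz functions $F$ with $\A F=0$, then \eqref{cancel} holds.
\end{theorem}

Together, these theorems characterize the endpoint inequality for all first order systems of constant rank. For currents without boundary, or equivalently closed forms, the answer is the following.

\begin{corollary}\label{cycles}
Let $K$ take values in $k$-covectors. Then \eqref{main} holds for all $k$-currents $F$ of finite mass with $\partial F=0$ if and only if $\int_{V\cap S^{d-1}}\langle K,\vec V\rangle\,d\Ha^{k-1}=0$ for every $k$-dimensional subspace $V$ with orienting $k$-vector $\vec V$. In particular, it holds for $k=1$ and all solenoidal charges if and only if
\begin{align*}
\sum_{j=1}^d\big(K_j(\xi)+K_j(-\xi)\big)\xi_j=0\qquad\text{for all }\xi\neq0.
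\end{align*}
\end{corollary}

Thus the condition conjectured in \cite{RSS} is sufficient, while it is necessary only for the even part of the kernel. For instance, $K=(x_1/|x|^2,0,\ldots,0)$ violates it and satisfies the inequality.

Corollary \ref{cycles} might suggest that it is always enough for $c$ to vanish on flat solutions. This is not so.

\begin{theorem}\label{example}
Consider divergence free measures $F$ on $\R^3$ with values in the symmetric matrices such that $F_{22}+F_{33}=0$. Both $F_{12}$ and $F_{22}$ vanish for every flat solution of dimension one. The inequality \eqref{main} with $k=1$ holds for $\I_2F_{22}$ and fails for $\I_2F_{12}$.
\end{theorem}

The proof of Theorem \ref{trace} has three parts. We split the cubes of all scales into trees on which $F$ is close to a positive measure times a vector, and pay for each tree with the growth of the $L^1$ norm of the mollifications of $F$. This way of paying comes from \cite{ASW,StolyarovHLS}. On each tree, the equation gives $L^2$ bounds for an open set of projections. Here we combine the projection onto an elliptic plane from \cite{ADHR} with an absorption argument like that of \cite{ADHRS}. As in the work of H. Martikainen and T. Orponen \cite{MO} and of A. Chang and X. Tolsa \cite{CT}, such bounds yield Lipschitz graphs, which we organize by stopping times in the manner of \cite{DS,Tolsa}. Finally, on a graph the equation shows that $e$, evaluated at the average density and the average tangent plane, is quadratically small. By \eqref{cancel}, the logarithmic terms are then summable over the scales.

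For operators of higher order, \eqref{wave} holds with $k=1$ whenever $\A$ is cocancelling, but it may fail at the least dimension of a flat solution \cite{ADHR}. In that case our results do not reach the endpoint, and we leave it as

\begin{openquestion}
Can \eqref{wave} be replaced in Theorem \ref{content} by the absence of non-zero flat solutions of dimension less than $k$?
\end{openquestion}

\section{Proofs}
We write $A\lesssim B$ for $A\leq CB$, where $C$ depends only on $\A$ and $K$ unless we say otherwise. A number is \emph{dyadic} if it is an integer power of two, and sums over $s$ or $t$ run over dyadic numbers. A cube $Q$ has side length $\ell(Q)$, and $\lambda Q$, $\lambda B$ denote concentric dilates. We put $\A^*=\sum A_\beta^T\partial^\beta$ and assume that $\|\nu\|_{\mathcal M^k}\leq1$.

Fix $\psi_0\in C_c^\infty((1/4,1))$ with $\sum_t\psi_0(r/t)=1$ for $r>0$, so that $\int\psi_0\,dr/r=\log2$. Set
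\begin{align*}
K^0(x):=\psi_0(|x|)K(x),\qquad T_tF(x):=t^{-k}\int K^0\Big(\frac{x-x'}{t}\Big)\cdot dF(x').
\end{align*}
Then $K[F]=\sum_tT_tF$ for bounded integrable $F$, and $\int_VK^0\cdot a\,d\Ha^k=c(a,V)\log2$.

We will often use the following covering fact. A bounded family of balls whose radii take finitely many values has a finite disjoint subfamily such that every ball of the family meets a selected ball of at least the same radius. We call this a \emph{greedy selection}.

\subsection{Lipschitz graphs}
Write $x=(y,z)\in\R^k\times\R^{d-k}$ in any orthonormal coordinates. Let $h\colon\R^k\to\R^{d-k}$ be Lipschitz and $X(y):=(y,h(y))$. In this subsection constants may depend on $\operatorname{Lip}h$. For bounded $g\colon\R^k\to\R^N$, let $G[g]$ be the image of $g\,dy$ under $X$. Fix an even probability density $\phi\in C_c^\infty(B(0,1))$ on $\R^k$, with dilates $\phi_t=t^{-k}\phi(\cdot/t)$. Fix also $\chi\in C_c^\infty(\R^d)$ equal to one on $B(0,2+\operatorname{Lip}h)$.

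Given $y$ and $t$, put $\bar g:=g*\phi_t(y)$ and $L:=\nabla h*\phi_t(y)$, and let $V$ be the graph of the linear map $L$. For unit vectors $\zeta$ and $v$, let $\xi:=(-L^T\zeta,\zeta)\in V^\perp$ and
\begin{align}\label{test}
\Psi(x'):=\frac1{m!}\,\phi\Big(\frac{y'-y}{t}\Big)\chi\Big(\frac{x'-X(y)}{t}\Big)\big(\xi\cdot(x'-X(y))\big)^m v.
\end{align}
We measure the errors made in replacing $G[g]$ by a flat measure with
\begin{align*}
S_tg(y)&:=T_tG[g](X(y))-\int_{\R^k}K^0(w,Lw)\cdot\bar g\;dw,\\
E_tg(y)&:=\sup_{\zeta,v}\Big|t^{-k}\int\A^*\Psi\cdot dG[g]-v\cdot A(\xi)\bar g\Big|.
\end{align*}
The integral subtracted in $S_tg$ is a bounded multiple of $c(\bar g,V)$. Hence \eqref{cancel} gives
\begin{align}\label{usecancel}
|T_tG[g](X(y))-S_tg(y)|\lesssim E_tg(y)+\sup_{\zeta,v}\,t^{-k}\Big|\int\A^*\Psi\cdot dG[g]\Big|.
\end{align}
The next proposition holds for arbitrary $g$, without any differential constraint.

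\begin{proposition}\label{graph}
If $g$ is supported in a ball of dyadic radius $r$, then the function
\begin{align*}
\Phi_rg:=\sup_{s\leq s'\leq r}\Big|\sum_{s\leq t\leq s'}S_tg\Big|+\sum_{t\leq r}E_tg
\end{align*}
satisfies $\|\Phi_rg\|_{L^1(\R^k)}\lesssim r^k\|g\|_\infty$.
\end{proposition}

\begin{proof}
We may assume that $r=1$, $\|g\|_\infty=1$, and the ball is $B(0,1)$. Then $\Phi_1g$ vanishes outside $B(0,2)$ and depends only on the restriction of $h$ to $B(0,3)$, modulo constants. So we may also assume that $h$ is supported in $B(0,4)$. The function $b:=(g,\nabla h)$ then satisfies $\|b\|_2+\|b\|_\infty\lesssim1$. For fixed $y$ and $t$ write $\tilde b(w):=b(y+tw)$, define $\tilde g$ similarly, and put
\begin{align*}
\bar b:=(\bar g,L),\qquad D(w):=\frac{h(y+tw)-h(y)}{t}-Lw.
\end{align*}
With $\phi^1\in C_c^\infty(\R^k)$ equal to one on the unit ball, we use the following variant of Dorronsoro's coefficients \cite{Dorronsoro}:
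\begin{align*}
\alpha_t(y):=\|\phi^1D\|_{H^{1/2}}+\|\phi^1(\tilde b-\bar b)\|_{H^{-1/2}}.
\end{align*}
As functions of $w$,
\begin{align*}
\big\|\phi^1\big(e^{2\pi i\eta\cdot w}-1-2\pi i\hat\phi(\eta)\eta\cdot w\big)\big\|_{H^{1/2}}&\lesssim\min(|\eta|^2,|\eta|^{1/2}),\\
\big\|\phi^1\big(e^{2\pi i\eta\cdot w}-\hat\phi(\eta)\big)\big\|_{H^{-1/2}}&\lesssim\min(|\eta|,|\eta|^{-1/2}).
\end{align*}
Plancherel's theorem in $y$ therefore yields
\begin{align}\label{dorr}
\sum_t\|\alpha_t\|_2^2\lesssim\sum_t\int\min(|t\eta|^2,|t\eta|^{-1})|\hat b(\eta)|^2\,d\eta\lesssim1.
\end{align}
For smooth $\Xi$ supported in the unit ball we have, with constants depending on $\|\Xi\|_{C^1}$,
\begin{align}\label{quadratic}
\Big|\int\Xi\,(\tilde b-\bar b)\Big|\lesssim\alpha_t,\qquad \int_{|w|<1}|D|^2+\Big|\int\Xi\,D\otimes(\tilde b-\bar b)\Big|\lesssim\alpha_t^2.
\end{align}

We first estimate $E_tg$. At the point $x'=X(y+tw)$ one has $\xi\cdot(x'-X(y))=t\,\zeta\cdot D(w)$. By the Leibniz rule, for $|w|<1$,
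\begin{align*}
\A^*\Psi(x')=\phi(w)A(\xi)^Tv+(\zeta\cdot D(w))\sum_{i=1}^k\partial_i\phi(w)\,\partial_iA(\xi)^Tv+O(|D(w)|^2).
\end{align*}
Integrate this against $\tilde g$. The first term gives $v\cdot A(\xi)\bar g$. In the second we may replace $\tilde g$ by $\tilde g-\bar g$, because $\int\partial_i\phi\,D=0$ by the choice of $L$. Thus $E_tg\lesssim\alpha_t^2$ by \eqref{quadratic}, and \eqref{dorr} bounds the sum.

For $S_tg$ we treat the odd and even parts of $K$ separately. If $K$ is odd, then $S_tg=T_tG[g]\circ X$, and $\sum_{s\leq t\leq s'}S_tg$ differs by $O(1)$ from a truncated singular integral on the graph. The maximal truncated operator of a smooth odd kernel, homogeneous of order $-k$, is bounded on $L^2$ of a $k$-dimensional Lipschitz graph \cite{CMM,David}. This gives the claim.

Let $K$ be even. Then $T_tG[g](X(y))=\int K^0(w,Lw+D(w))\cdot\tilde g(w)\,dw$, so Taylor's formula and \eqref{quadratic} give
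\begin{align*}
S_tg(y)=\int K^0(w,Lw)\cdot(\tilde g-\bar g)\,dw+\int\big(\partial_zK^0(w,Lw)D(w)\big)\cdot\bar g\,dw+O(\alpha_t^2).
\end{align*}
Bogovski\u{\i}'s linear operator writes a function in $C_c^\infty(B(0,1))$ with mean zero as the divergence of a field in $C_c^\infty(B(0,1))$. By symmetrization, an even or odd function is the divergence of a field of the opposite parity. Apply this to the odd function $\partial_zK^0(w,Lw)$ and integrate by parts, noting that $\nabla D(w)=\nabla h(y+tw)-L$. The two integrals above become a single integral of $\tilde b-\bar b$ against an even kernel. Since $\bar b=\int\phi\tilde b$, subtracting a multiple of $\phi$ turns it into an integral of $\tilde b$ against an even kernel with mean zero. A second application of Bogovski\u{\i}'s operator gives
\begin{align*}
S_tg(y)=\int\Div_w\Xi(\bar b,w)\cdot\tilde b(w)\,dw+O(\alpha_t^2),
\end{align*}
where $\Xi$ is smooth in both variables, odd in $w$, and supported in $\{|w|<1\}$.

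Define the vector field $U_t(y):=\int\Xi(b*\phi_t(y),w)\cdot b(y+tw)\,dw$. All derivatives of $\Xi$ have mean zero in $w$, and $t|\nabla(b*\phi_t)|\lesssim\alpha_t$. It follows from \eqref{quadratic} that
\begin{align*}
S_tg=v_t+O(\alpha_t^2),\qquad v_t:=-t\Div U_t,\qquad |U_t|+t^2|\nabla^2U_t|\lesssim\alpha_t.
\end{align*}
Hence $|\hat v_t(\eta)|\leq\min(|t\eta|,|t\eta|^{-1})\beta_t(\eta)$ with $\|\beta_t\|_2\lesssim\|\alpha_t\|_2$. By \eqref{dorr}, the sum $v_0:=\sum_{t\leq1}2^{0}v_t$ of these functions, which we denote by $\mathbf v$, has $\|\mathbf v\|_2\lesssim1$. Moreover,
\begin{align*}
\Big\|\sum_{s\leq t\leq1}v_t-\mathbf v*\phi_s\Big\|_2\lesssim\sum_t\min(s/t,t/s)\|\alpha_t\|_2,
\end{align*}
and the right-hand side is square summable in $s$. Since $|\mathbf v*\phi_s|\lesssim\M\mathbf v$, we obtain $\|\sup_s|\sum_{s\leq t\leq1}v_t|\|_2\lesssim1$. Together with \eqref{dorr}, this completes the proof.
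\end{proof}

\subsection{Almost positive solutions}
Let $\A F=0$, let $\rho$ be a $1$-Lipschitz function with $\inf\rho>0$, and let $0<\eps<1/(10d)$. We suppose that, above the scale $\rho$, the measure $F$ is represented by a measure $\mu\geq0$ and a density $f$ with $|f|\leq1$, in the sense that
\begin{align}\label{H1}
\Big|\int g\cdot dF-\int g\cdot f\,d\mu\Big|\leq\eps\int\rho(x)\sup_{B(x,\eps\rho(x))}|\nabla g|\;d\mu(x),\qquad g\in C_c^1.
\end{align}
We suppose also that $f$ is almost a constant unit vector on balls. That is, for some $\Lambda\geq1$ and $r_0>0$,
\begin{align}\label{H2}
\min_{|a|=1}\int_{B(x,t)}(1-a\cdot f)\,d\mu\leq\eps\mu(B(x,\Lambda t))\qquad\text{for dyadic }t\in[\rho(x),r_0].
\end{align}
From \eqref{H1} alone it follows that if $t\geq\rho(x)$ and $g\in C_c^1(B(x,t))$, then
\begin{align}\label{basic}
\Big|\int g\cdot dF\Big|\lesssim(\|g\|_\infty+t\|\nabla g\|_\infty)\,\mu(B(x,2t)).
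\end{align}
In particular $|T_tF(x)|\lesssim\theta(x,2t)$, where $\theta(x,t):=t^{-k}\mu(B(x,t))$. Define
\begin{align*}
T^*_rF(x):=\sup_{\rho(x)\leq s\leq s'\leq r}\Big|\sum_{s\leq t\leq s'}T_tF(x)\Big|,
\end{align*}
which is zero if $r<\rho(x)$. In this subsection constants may depend on $\Lambda$.

\begin{proposition}\label{positive}
There is $\eps=\eps(\A,K,\Lambda)$ such that \eqref{H1} and \eqref{H2} imply
\begin{align*}
\int_BT_r^*F\;d\nu\lesssim\mu(4\Lambda B)
\end{align*}
for every ball $B$ of dyadic radius $r\leq r_0/4$.
\end{proposition}

If $\mu(4\Lambda B)=0$, or if $\rho>r$ on $B$, then $T_r^*F=0$ on $B$. Otherwise we normalize so that $B=B(0,1)$ and $\mu(4\Lambda B)=1$. By \eqref{H2} there is then a unit vector $a$ such that the measure $\sigma:=(1-a\cdot f)\mu$ satisfies $\sigma(4B)\leq\eps$.

By \eqref{wave} and compactness of the unit sphere, there are $\tau=\tau(\A)\in(0,1)$ and orthonormal coordinates $(y,z)$, depending on $a$, such that
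\begin{align}\label{elliptic}
|A(\pi^T\xi)a|\gtrsim|\xi|^m,\qquad\xi\in\R^k,
\end{align}
for each map $\pi(y,z)=y-Lz$ with $|L|\leq2\tau$. Here $|L|$ is the Hilbert--Schmidt norm.

Fix a small dyadic $t_*\leq1/(8\Lambda)$, depending only on $d$, $\tau$, and $\Lambda$. Let $0<\delta<1<H$ be parameters. We call a ball $B(x,r)$ with $x\in B$ and dyadic $r\in[\rho(x),t_*]$ \emph{regular} if
\begin{gather*}
\theta(x,t)\geq\delta\qquad\text{for dyadic }t\in[r,t_*],\\
\theta(x,t)\leq2^kH\quad\text{and}\quad\sigma(B(x,t))\leq2^k\sqrt\eps\,t^k\qquad\text{for all }t\in[r,1].
\end{gather*}

\begin{lemma}\label{key}
Let $B_j=B(x_j,r_j)$ be finitely many disjoint regular balls. If $\eps$ is sufficiently small in terms of $\delta$, then
\begin{align}
\sum_jr_j^k\,\theta(x_j,r_j)^2&\lesssim1,\label{key1}\\
\sum_jr_j^k\Big|\sum_{r_j\leq t\leq t_*}T_tF(x_j)\Big|&\leq C(\delta,H).\label{key2}
\end{align}
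The constant in \eqref{key1} does not depend on $\delta$ or $H$.
\end{lemma}

\begin{proof}
Put $\Delta(x):=\min_j(r_j+|x-x_j|)$. Then $\Delta\geq\rho$, and $\Delta\geq1$ outside $2B$.

\smallskip
\emph{Step 1: Projections.} Fix $\pi$ as in \eqref{elliptic} and a small $\eta>0$. For $g\in L^2(\R^k)$ set
\begin{align*}
g^*(x):=\sup_{r\geq\eta\Delta(x)}\fint_{B(\pi x,r)}|g|,\qquad\cN:=\sup_{\|g\|_2\leq1}\int_{4B}g^*\,d\mu<\infty.
\end{align*}
We will prove that $\cN\lesssim1$.

We first show that, for $\|g\|_2\leq1$,
\begin{align}\label{polar}
\int_{4B}|f-a|\,g^*\,d\mu\leq C_\eta\,\eps^{1/4}\delta^{-1/2}(\cN+1).
\end{align}
Suppose that $g^*(x)>\lambda$. Then the average of $|g|$ over $B(\pi x,t)$ exceeds $c_\eta\lambda$ for some dyadic $t\geq\Delta(x)$. If $\lambda\geq C_\eta$, the Cauchy--Schwarz inequality forces $t\leq t_*$. For some $j$ we have $r_j\leq t$ and $x\in B':=B(x_j,t)$. On $B'$ we have $\Delta\leq2t$, and so $g^*\geq c'_\eta\lambda$ there. Regularity gives $\sigma(3B')\lesssim\sqrt\eps\,\delta^{-1}\mu(B')$. A greedy selection now shows that
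\begin{align*}
\sigma(\{g^*>\lambda\})\lesssim\sqrt\eps\,\delta^{-1}\mu(2B\cap\{g^*\geq c'_\eta\lambda\}),\qquad\lambda\geq C_\eta.
\end{align*}
Integration in $\lambda$ gives $\int_{4B}g^*d\sigma\leq C_\eta\sqrt\eps\,\delta^{-1}(\cN+1)$. Since $|f-a|^2\leq2(1-a\cdot f)$, the Cauchy--Schwarz inequality yields \eqref{polar}.

Next we construct a test function. Let $\|g\|_2\leq1$ and $w:=\M g$. Split $w=w_0+w_1$, where $\hat w_0$ is the restriction of $\hat w$ to the unit ball. Then $\|w_0\|_\infty+\|w_1\|_2\lesssim1$. With $p(\xi):=A(\pi^T\xi)a$, define $\psi$ by $\hat\psi=(2\pi i)^{-m}|p|^{-2}p\,\hat w_1$. By \eqref{elliptic}, $\|\psi\|_{H^m}\lesssim1$. Moreover,
\begin{align*}
\A^*(\psi\circ\pi)=b\circ\pi,\qquad |b|\lesssim|\nabla^m\psi|,\qquad a\cdot b=w_1.
\end{align*}
Choose functions $\phi^\beta\in C_c^\infty(B(0,1))$ dual to the monomials $y^\beta$, $|\beta|<m$. For large $R$, put
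\begin{align*}
\tilde\phi:=\phi-\sum_{1\leq|\beta|<m}\Big(\int y^\beta\phi\Big)R^{-k-|\beta|}\phi^\beta(\cdot/R).
\end{align*}
This function has integral one, its moments of orders $1,\ldots,m-1$ vanish, and $|\tilde\phi-\phi|\lesssim R^{-k-1}1_{B(0,R)}$. Take a smooth partition of unity $\{\vartheta_t\}$ on $\R^d$, with $\vartheta_t\geq0$ supported in $\{t/4\leq\Delta\leq4t\}$ and $|\nabla^i\vartheta_t|\lesssim_i t^{-i}$. Take also a cutoff $\chi_0\in C_c^\infty(3B;[0,1])$ equal to one on $2B$. Set
\begin{align*}
Z:=\chi_0\sum_t\vartheta_t\,(\psi*\tilde\phi_{\eta t})\circ\pi.
\end{align*}
If $t$ and $t'$ are comparable to $\Delta(x)$, the moment conditions imply that
\begin{align*}
|\nabla^{m-i}\psi*(\tilde\phi_{\eta t}-\tilde\phi_{\eta t'})|(\pi x)\leq C_R(\eta t)^i(\nabla^m\psi)^*(x),\qquad0\leq i\leq m.
\end{align*}
Since $\sum_t\nabla^i\vartheta_t=0$ for $i\geq1$, this controls the terms in which derivatives fall on $\vartheta_t$. The terms with derivatives of $\chi_0$ are bounded by $C_{R,\eta}$, because $\Delta\geq1$ on their support. Thus
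\begin{gather*}
\Big|\A^*Z-\chi_0\sum_t\vartheta_t\,(b*\tilde\phi_{\eta t})\circ\pi\Big|\leq C_R\,\eta\,(\nabla^m\psi)^*+C_{R,\eta},\\
|\A^*Z|+\Delta|\nabla\A^*Z|\leq C_{R,\eta}\big((\nabla^m\psi)^*+1\big).
\end{gather*}

We have $\int\A^*Z\cdot dF=0$. By \eqref{H1}, the last bound, and \eqref{polar},
\begin{align*}
\Big|\int a\cdot\A^*Z\;d\mu\Big|\leq C_{R,\eta}\,\eps^{1/4}\delta^{-1/2}(\cN+1).
\end{align*}
On the other hand, $w=\M g\gtrsim g^*(x)$ on $B(\pi x,\eta t)$ whenever $\vartheta_t(x)\neq0$. Hence at such points
\begin{align*}
(w_1*\tilde\phi_{\eta t})(\pi x)\geq c\,g^*(x)-CR^{-1}w^*(x)-C,
\end{align*}
with $c$ and $C$ independent of $R$ and $\eta$. Finally, $g^*\leq C_\eta$ outside $2B$. Combining these estimates and taking the supremum over $g$, we find
\begin{align*}
\cN\leq\big(CR^{-1}+C_R\,\eta+C_{R,\eta}\,\eps^{1/4}\delta^{-1/2}\big)(\cN+1)+C_{R,\eta}.
\end{align*}
Choose $R$, then $\eta$, and then $\eps$ so that the first factor is at most $1/2$. This proves that $\cN\lesssim1$.

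Let $\tilde\mu$ be obtained from $\mu|_{2B}$ by spreading the mass at each $x$ uniformly over $B(x,\Delta(x))$. Since $\int|g|\circ\pi\,d\tilde\mu\lesssim\int_{2B}g^*d\mu$, we have
\begin{align}\label{projection}
\|\pi_\#\tilde\mu\|_{L^2(\R^k)}\lesssim1\qquad\text{whenever }|L|\leq2\tau.
\end{align}
The part $\tilde\mu_j$ of $\tilde\mu$ that comes from $B_j$ is supported in $3B_j$. Therefore
\begin{align*}
\sum_jr_j^{-k}\mu(B_j)^2\lesssim\sum_j\|\pi_\#\tilde\mu_j\|_2^2\leq\|\pi_\#\tilde\mu\|_2^2,
\end{align*}
which proves \eqref{key1}. For the rest of the proof, constants may depend on $\delta$ and $H$, except those that measure distances.

\smallskip
\emph{Step 2: Graphs.} Let $\mathcal C:=\{(y,z):|y|\leq\tau|z|\}$. For $(y,z)\in\mathcal C$ and small $s$, the set of matrices $L$ with $|L|\leq2\tau$ and $|y-Lz|<s$ has Lebesgue measure $\gtrsim(s/|z|)^k$. Also, by \eqref{projection}, $(\tilde\mu\times\tilde\mu)(\{|\pi x-\pi x'|<s\})\lesssim s^k$. Integrating in $L$ and using Fatou's lemma as $s\to0$, we get
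\begin{align}\label{cone}
\iint_{x-x'\in\mathcal C\setminus\{0\}}\frac{d\tilde\mu(x)\,d\tilde\mu(x')}{|x-x'|^k}\lesssim1.
\end{align}

Let $\cT$ be the family of dyadic cubes $Q$ such that $x_j\in Q$ and $r_j\leq\ell(Q)\leq t_*$ for some $j$. Regularity gives $\tilde\mu(7Q)\geq\delta\ell(Q)^k$ for $Q\in\cT$. Fix a large $J=J(d,\tau)$. Call $Q\in\cT$ \emph{bad} if there is $Q'\in\cT$ of the same size such that the difference $(y,z)$ of the centers satisfies
\begin{align*}
|y|\leq\tau|z|/2,\qquad J\ell(Q)\leq|z|\leq8J\ell(Q).
\end{align*}
Then $x-x'\in\mathcal C$ and $|x-x'|\asymp\ell(Q)$ on $7Q\times7Q'$. These products have bounded overlap, so \eqref{cone} gives $\sum_{Q\text{ bad}}\ell(Q)^k\lesssim1$.

Declare the bad cubes and the cubes of $\cT$ of side $t_*$ to be \emph{tops}. Assign each cube of $\cT$ to the smallest top that contains it. This splits $\cT$ into trees $\cS$ with tops $Q_\cS$, and
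\begin{align}\label{tops}
\sum_\cS\ell(Q_\cS)^k\lesssim1.
\end{align}
The centers of any two cubes $Q,Q'\in\cS$ satisfy
\begin{align*}
|z_Q-z_{Q'}|\leq4\tau^{-1}|y_Q-y_{Q'}|+4J(\ell(Q)+\ell(Q')).
\end{align*}
Indeed, otherwise take the dyadic $t$ with $2Jt\leq|z_Q-z_{Q'}|<4Jt$. Then $\ell(Q),\ell(Q')\leq t<\ell(Q_\cS)$, and the ancestors of $Q$ and $Q'$ of side $t$ are bad, which is impossible. Define a Lipschitz map $h$ by its coordinates
\begin{align*}
h_i(y):=\min_{Q\in\cS}\big(z_{Q,i}+4J\ell(Q)+4\tau^{-1}|y-y_Q|\big).
\end{align*}
Then $|h_i(y_Q)-z_{Q,i}|\leq4J\ell(Q)$. With $\Delta_\cS(x):=\min_{Q\in\cS}(\ell(Q)+\dist(x,Q))$, it follows that
\begin{align}\label{near}
|z-h(y)|+\rho(x)\lesssim\Delta_\cS(x)\qquad\text{for all }x=(y,z).
\end{align}
If $t\geq\Delta_\cS(x)$, then $B(x,t)$ lies in a ball $B(x_i,Ct)$ with $r_i\leq t$. Since the $B_j$ are disjoint and $\delta r_j^k\leq\mu(B_j)$, regularity gives
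\begin{align}\label{growth}
\mu(4B\cap B(x,t))+\sum_{x_j\in B(x,t),\;r_j\leq t}r_j^k\lesssim t^k,\qquad t\geq\Delta_\cS(x).
\end{align}

\smallskip
\emph{Step 3: The estimate on one tree.} Fix $\cS$ and write $\ell:=\ell(Q_\cS)$. Consider the indices $j$ with $x_j\in Q_\cS$ and $r_j\leq\ell$. Let $s_j$ be the least side, not smaller than $r_j$, of a cube of $\cS$ that contains $x_j$. In view of \eqref{tops}, the estimate \eqref{key2} will follow from
\begin{align}\label{onetree}
\sum_jr_j^k\Big|\sum_{s_j\leq t\leq\ell}T_tF(x_j)\Big|\lesssim\ell^k.
\end{align}
Let $\Omega$ be a dilate of $Q_\cS$, by a factor depending on $d$ and $\tau$, that contains all the balls used below. We choose $t_*$ so small that $\Omega\subset4B$.

We move $f\mu|_\Omega$ to the graph of $h$ by a device from non-doubling Calder\'on--Zygmund theory \cite{Tolsa}. For a dyadic cube $I\subset\R^k$, let $\Omega_I$ be the set of $x=(y,z)\in\Omega$ with $y\in I$ and $\Delta_\cS(x)\leq\ell(I)<2\Delta_\cS(x)$. Only finitely many of these sets are non-empty. By \eqref{near} and \eqref{growth}, $\sum_{I'\subset I}\mu(\Omega_{I'})\leq C_6\ell(I)^k$. Starting from the smallest cubes, define
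\begin{align*}
Y_I:=\Big\{y\in I:\sum_{I'\subsetneq I}\frac{\mu(\Omega_{I'})}{|Y_{I'}|}1_{Y_{I'}}(y)\leq2C_6\Big\},\qquad g_I:=\frac{1_{Y_I}}{|Y_I|}\int_{\Omega_I}f\,d\mu.
\end{align*}
Chebyshev's inequality gives $|Y_I|\geq|I|/2$. Hence $\|g_I\|_\infty\leq2\mu(\Omega_I)/|I|$. Considering the largest $I$ with $y\in Y_I$, we also see that $\sum_I|g_I(y)|\leq4C_6$. Put
\begin{align*}
g:=\sum_Ig_I,\qquad g^t:=\sum_{\ell(I)\leq t}g_I=g-\sum_{\ell(I)>t}g_I.
\end{align*}
Apply Proposition \ref{graph} to $g$ with $r\asymp\ell$, and to each $g_I$ with $r\asymp\ell(I)$. The sum $\Phi$ of the resulting functions satisfies
\begin{align}\label{Phi}
\sup_{s}\Big|\sum_{s\leq t\leq\ell}S_tg^t\Big|+\sum_{t\leq\ell}E_tg^t\leq\Phi,\qquad\|\Phi\|_1\lesssim\ell^k+\mu(\Omega)\lesssim\ell^k.
\end{align}

Let $s_j\leq t\leq\ell$, and let $\Theta$ be supported in $B(x_j,Ct)$ with $|\Theta|+t|\nabla\Theta|\lesssim1$. We claim that
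\begin{align}\label{compare}
t^{-k}\Big|\int\Theta\cdot d(F-G[g^t])\Big|\lesssim q_j(t):=t^{-k-1}\int_{B(x_j,C't)}\Delta_\cS\;d\mu.
\end{align}
Indeed, \eqref{H1} and \eqref{near} allow us to replace $F$ by $f\mu$. In passing from $f\mu$ to $G[g^t]$, the mass at $x$ is discarded if $\Delta_\cS(x)>t$, and is moved by at most $C\Delta_\cS(x)$ otherwise. In either case the change is $O(\Delta_\cS(x)/t)$ per unit of mass, and it vanishes outside $B(x_j,C't)$.

Write $x_j=(y_j,z_j)$ and let $y\in B(y_j,s_j)$. Then $|X(y)-x_j|\lesssim s_j$, so that \eqref{basic} and \eqref{growth} give $|T_tF(x_j)-T_tF(X(y))|\lesssim s_j/t$. Apply \eqref{compare} to $\Theta=K^0((X(y)-\cdot)/t)$ and to $\Theta=\A^*\Psi$, with $\Psi$ as in \eqref{test}. Since $\int\A^*\Psi\cdot dF=0$, we obtain from \eqref{usecancel} that
\begin{align*}
|T_tF(x_j)-S_tg^t(y)|\lesssim s_j/t+q_j(t)+E_tg^t(y).
\end{align*}
By \eqref{Phi},
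\begin{align*}
\Big|\sum_{s_j\leq t\leq\ell}T_tF(x_j)\Big|\lesssim1+\sum_{s_j\leq t\leq\ell}q_j(t)+\inf_{B(y_j,s_j)}\Phi.
\end{align*}

It remains to multiply by $r_j^k$ and sum. The first term contributes $O(\ell^k)$ by \eqref{growth}. If $x\in B(x_j,C't)$ and $s_j\leq t$, then $\Delta_\cS(x)\lesssim t$. So, again by \eqref{growth}, the second term contributes at most a constant times
\begin{align*}
\int_\Omega\;\sum_{t\gtrsim\Delta_\cS(x)}\frac{\Delta_\cS(x)}{t}\;d\mu(x)\lesssim\ell^k.
\end{align*}
For the third, make a greedy selection among the balls $B(y_j,s_j)$ on which $\inf\Phi>\lambda$. If such a ball meets a selected ball $B(y_i,s_i)$ with $s_i\geq s_j$, then $|x_j-x_i|\lesssim s_i$ by \eqref{near}. Thus \eqref{growth} bounds the sum of $r_j^k$ over these balls by $C\sum_is_i^k\lesssim|\{\Phi>\lambda\}|$. Integration in $\lambda$ and \eqref{Phi} complete the proof of \eqref{onetree}.
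\end{proof}

\begin{proof}[Proof of Proposition \ref{positive}]
For a ball $B$ of radius $r$ put $P(B):=r^{-k/2}\mu(4\Lambda B)^{3/2}$. Let $C_*$ be the least constant such that
\begin{align*}
\int_B(T_r^*F)^{3/2}\,d\nu\leq C_*P(B)
\end{align*}
for all balls of dyadic radius $r\leq r_0/4$. It is finite by \eqref{basic}, because $\inf\rho>0$. By H\"older's inequality it suffices to prove that $C_*\lesssim1$.

Normalize $B$ as above, so that $P(B)=1$. Assume that $H\geq t_*^{-k}$ and $\sqrt\eps\leq t_*^k$, and let $\lambda>0$. For $x\in B$, let $r(x)$ be the largest dyadic $t\leq t_*$ for which one of the following holds:
\begin{enumerate}
\item[(a)] $t<\rho(x)$;
\item[(b)] $\theta(x,t)<\delta$;
\item[(c)] $\theta(x,t)>H$;
\item[(d)] $\sigma(B(x,t))>\sqrt\eps\,t^k$;
\item[(e)] $|\sum_{t\leq s\leq t_*}T_sF(x)|>\lambda$.
\end{enumerate}
The \emph{type} of $x$ is the first of these conditions that holds at $t=r(x)$. In all cases $\theta(x,t)\leq2^kH$ for $t\in[r(x),1]$, and
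\begin{align*}
T_1^*F(x)\leq C+2\lambda+T^*_{r(x)}F(x).
\end{align*}
For type (a) the last term vanishes.

For types (c), (d), and (e), the ball $B(x,r(x))$ is regular. Make a greedy selection $\{B_j\}$ for each type. Using \eqref{key1}, the bound $\sigma(4B)\leq\eps$, and \eqref{key2} respectively, we see that $\sum r_j^k$ is at most a constant times $H^{-2}$, $\sqrt\eps$, and $C(\delta,H)/\lambda$. Moreover, $P(2B_j)\lesssim H^{3/2}r_j^k$.

For type (b) we first descend to a doubling scale. Fix a dyadic $\Lambda_1\geq8\Lambda$. Let $r'(x)$ be the first of the radii $r'=r(x)\Lambda_1^{-i}$, $i\geq1$, for which
\begin{align*}
r'<\rho(x)\qquad\text{or}\qquad\mu(B(x,\Lambda_1r'))\leq\Lambda_1^{k+1}\mu(B(x,r')).
\end{align*}
Until then, $\theta$ decreases by a factor $\Lambda_1$ at every step. Therefore $\theta(x,\Lambda_1r'(x))\leq\delta$, and summing a geometric series gives
\begin{align*}
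T^*_{r(x)}F(x)\leq CH+T^*_{r'(x)}F(x).
\end{align*}
Make a greedy selection $\{B_j\}$ among the balls $B(x,r'(x))$ with $r'(x)\geq\rho(x)$. These satisfy $P(2B_j)\lesssim\delta^{1/2}\mu(B_j)$, and $\sum\mu(B_j)\leq1$.

Let $\mathcal B$ consist of the doubles of all the selected balls. We have shown that
\begin{align*}
\sum_{B'\in\mathcal B}P(B')\lesssim\delta^{1/2}+H^{-1/2}+H^{3/2}\big(\sqrt\eps+C(\delta,H)/\lambda\big).
\end{align*}
Choose $\delta$ and $H$, then $\lambda$, and then $\eps$ so that Lemma \ref{key} applies and the left-hand side is at most $1/4$. A point at which one of the selected families was formed lies in some $B'\in\mathcal B$ whose radius $r(B')$ is at least its own stopping radius. Since $T^*_rF$ increases with $r$,
\begin{align*}
(T_1^*F)^{3/2}\leq C+2\sum_{B'\in\mathcal B}1_{B'}\,(T^*_{r(B')}F)^{3/2}\qquad\text{on }B.
\end{align*}
Integrating against $\nu$ and taking the supremum over $B$, we obtain $C_*\leq C+C_*/2$.
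\end{proof}

\subsection{Reduction to almost positive solutions}
Let $\omega_t$ be the uniform probability density on $B(0,t)\subset\R^d$, and let $\varphi_t:=\omega_{t/2}*\omega_{t/4}*\cdots$. This is a smooth probability density supported in $\overline{B(0,t)}$, and $\varphi_{2t}=\omega_t*\varphi_t$. Define
\begin{align*}
u_t:=F*\varphi_t,\qquad\gamma_t:=\omega_t*|u_t|-|u_{2t}|\geq0.
\end{align*}
The norms $\|\gamma_t\|_1=\|u_t\|_1-\|u_{2t}\|_1$ telescope, so that
\begin{align}\label{telescope}
\sum_t\|\gamma_t\|_1\leq|F|(\R^d).
\end{align}
The next proposition stops the mollification of $F$ at a variable scale.

\begin{proposition}\label{stopped}
Let $\varrho$ be a positive $\frac12$-Lipschitz function and $\chi_s:=\min(1,s/\varrho)$. There are a locally finite measure $\mu\geq0$ and a function $f$ with $|f|\leq1$ such that
\begin{align}\label{stop1}
\Big|\int g\cdot dF-\int g\cdot f\,d\mu\Big|\leq2\int\varrho(x)\sup_{B(x,\varrho(x))}|\nabla g|\;d\mu(x),\qquad g\in C^1_c.
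\end{align}
Moreover, if $B$ has dyadic radius $t$ and $\varrho\leq t$ on $B$, then
\begin{align}\label{stop2}
\mu(B)\leq\int_{2B}|u_t|+\Gamma(B),\qquad\min_{|a|=1}\int_B(1-a\cdot f)\,d\mu\lesssim\Gamma(B),
\end{align}
where $\Gamma(B):=\sum_{s\leq2t}\int_{3B}\chi_{2s}\gamma_s$.
\end{proposition}

\begin{proof}
Put $p_s:=\omega_s*\chi_{2s}-\chi_s$. The Lipschitz condition gives
\begin{align*}
\omega_s*\chi_{2s}\geq\min\Big(1,\frac{2s}{\varrho+s/2}\Big).
\end{align*}
Where $\varrho\leq3s/2$, we therefore have $\omega_s*\chi_{2s}=1$ and $p_s\geq0$, with $p_s=0$ if $\varrho\leq s$. Where $\varrho>3s/2$, we have $p_s\geq s/(2\varrho)$. Define $\mu$ and $f$ by
\begin{align*}
d\mu:=\sum_sp_s|u_s|\,dx,\qquad f\,d\mu:=\sum_sp_su_s\,dx.
\end{align*}

We begin with \eqref{stop2}, which also shows that $\mu$ is locally finite. Let $B=B(x_0,t)$, $|a|\leq1$, and $w_s:=|u_s|-a\cdot u_s\geq0$. Then $\omega_s*w_s=w_{2s}+\gamma_s$. The functions $\chi'_s:=\chi_s1_{B(x_0,t+s)}$ satisfy $\omega_s*\chi'_{2s}\geq\chi'_s+p_s1_B$. Hence
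\begin{align*}
\int\chi_s'w_s+\int_Bp_sw_s\leq\int\chi'_{2s}(w_{2s}+\gamma_s).
\end{align*}
Sum over $s<t$, and note that $p_s=0$ on $B$ for $s\geq t$. This gives
\begin{align*}
\int_B(1-a\cdot f)\,d\mu\leq\int_{2B}w_t+\Gamma(B).
\end{align*}
The choice $a=0$ is the first inequality in \eqref{stop2}. For the second, pick $x'\in\frac12B$ at which $\gamma_{2t}$ does not exceed its average over $\frac12B$, and a unit vector $a$ with $w_{4t}(x')=0$. Since $\omega_t*\omega_{2t}\gtrsim t^{-d}$ on $B(0,5t/2)$,
\begin{align*}
\int_{2B}w_t\lesssim t^d(\omega_{2t}*\omega_t*w_t)(x')=t^d(\gamma_{2t}+\omega_{2t}*\gamma_t)(x')\lesssim\int_{3B}(\gamma_t+\gamma_{2t}).
\end{align*}
The last integral is at most $\Gamma(B)$, because $\varrho\leq2t$ on $3B$.

For \eqref{stop1}, let $Z_s:=\int(1-\chi_s)g\cdot u_s$. This vanishes for large $s$ and tends to $\int g\cdot dF$ as $s\to0$. We have
\begin{align*}
Z_{2s}=\iint\omega_s(x-x')(1-\chi_{2s}(x'))\,g(x')\cdot u_s(x)\;dx'\,dx.
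\end{align*}
If $g(x')$ is replaced by $g(x)$, the right-hand side becomes $Z_s-\int p_s\,g\cdot u_s$. The error comes only from points $x$ with $\varrho(x)>3s/2$, where $s\leq2\varrho p_s$. It is therefore at most $2\int\varrho(x)\sup_{B(x,\varrho(x))}|\nabla g|\,p_s(x)|u_s(x)|\,dx$. Summation in $s$ gives \eqref{stop1}.
\end{proof}

We are now ready to prove the trace inequality.

\begin{proof}[Proof of Theorems \ref{content} and \ref{trace}]
The main point is that, uniformly in the dyadic numbers $t_0\leq t_1$,
\begin{align}\label{finite}
\int\Big|\sum_{t_0\leq t\leq t_1}T_tF\Big|\,d\nu\lesssim|F|(\R^d).
\end{align}
We work with the dyadic cubes of side between $t_0$ and $t_1$. For such a cube $Q$ put
\begin{align*}
\gamma(Q):=\sum_{s\leq2\ell(Q)}\frac{s}{\ell(Q)}\int_{11Q}\gamma_s,
\end{align*}
and for a family $\cT$ put $\gamma(\cT):=\sum_{Q\in\cT}\gamma(Q)$. By \eqref{telescope}, $\sum_Q\gamma(Q)\lesssim|F|(\R^d)$. Write $Q'\sim Q$ if $\ell(Q')=\ell(Q)$ and $Q'\subset15Q$. This relation is symmetric. Let $\Lambda=\Lambda(d)$ be large, take $\eps$ from Proposition \ref{positive}, and let $\eps_1$ be a small dimensional multiple of $\eps^2$.

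We construct trees generation by generation, starting from the smallest cubes. The tree $\cT(Q)$ consists of $Q$ together with the trees $\cT(Q')$ of those children $Q'$ of $Q$ that have not been marked. A cube $Q$ is \emph{heavy} if
\begin{align*}
\sum_{Q'\sim Q}\gamma(\cT(Q'))>\eps_1\int_{25Q}|u_{\ell(Q)}|.
\end{align*}
We mark every $Q'\sim Q$ for each heavy $Q$, and pass to the next generation. At the end we also mark all cubes of side $t_1$. The trees $\cT(R)$ with $R$ marked partition the cubes. If $R\sim Q$, then $9R\subset25Q$. Hence
\begin{equation}\label{packing}
\begin{aligned}
\sum_{R\text{ marked}}\int_{9R}|u_{\ell(R)}|&\lesssim|F|(\R^d)+\sum_{Q\text{ heavy}}\int_{25Q}|u_{\ell(Q)}|\\
&\lesssim|F|(\R^d)+\eps_1^{-1}\sum_{R\text{ marked}}\gamma(\cT(R))\lesssim|F|(\R^d).
\end{aligned}
\end{equation}

Fix a marked cube $R$, let $\cT=\cT(R)$, and put $\rho(x):=\min_{Q\in\cT}(\ell(Q)+\dist(x,Q))$. Proposition \ref{stopped} with $\varrho=\eps\rho/2$ provides $\mu$ and $f$ satisfying \eqref{H1}. If $Q\in\cT$, $t=\ell(Q)$, and $x\in5Q$, then $\varrho\leq t$ on $B(x,t)$. We claim that
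\begin{align}\label{cost}
\Gamma(B(x,t))\leq\frac8\eps\sum\big\{\gamma(P):P\in\cT,\ \ell(P)\leq t,\ P\subset15Q\big\}.
\end{align}
To see this, let $x'\in11Q$, $s\leq2t$, and $s':=\max(s,\rho(x'))$. Then $\chi_{2s}(x')\leq4s/(\eps s')$. If $s'\geq t$, take $P=Q$. Otherwise take $P\in\cT$ with $s'\leq\ell(P)<2s'$ and $\dist(x',P)\leq\ell(P)$. A suitable ancestor of the cube that attains $\rho(x')$ has these properties. In both cases $P$ occurs in \eqref{cost}, $x'\in11P$, $s\leq2\ell(P)$, and $\chi_{2s}(x')\leq8s/(\eps\ell(P))$. This proves the claim.

We verify \eqref{H2} with $r_0=\ell(R)/2$. If $t\in[\rho(x),r_0]$ is dyadic, there is $Q\in\cT$ of side $t$ with $x\in5Q$. This cube is not marked, and hence not heavy. Each $P$ in \eqref{cost} belongs to $\cT(Q')$ for some $Q'\sim Q$. Therefore
\begin{align*}
\Gamma(B(x,t))\leq\frac{8\eps_1}{\eps}\int_{25Q}|u_t|\leq C_d\frac{\eps_1}{\eps}\,\mu(B(x,\Lambda t)).
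\end{align*}
The last step is \eqref{basic}, applied to translates of $\varphi_t$; it fixes $\Lambda$ in terms of $d$ alone. By \eqref{stop2} and the choice of $\eps_1$, we obtain \eqref{H2}.

For $x\in R$, the sides of the cubes of $\cT$ that contain $x$ form an interval of dyadic numbers, all at least $\rho(x)$. Cover $R$ by a bounded number of balls $B$ of a dyadic radius $r\asymp\ell(R)$, chosen so that $4r\leq r_0$ and $4\Lambda B\subset5R$. Use Proposition \ref{positive} for the scales up to $r$, and \eqref{basic} for the boundedly many larger ones. This gives
\begin{align*}
\int_R\Big|\sum_{Q\in\cT}1_Q\,T_{\ell(Q)}F\Big|\,d\nu\lesssim\mu(5R)\lesssim\int_{9R}|u_{\ell(R)}|+\gamma(\cT),
\end{align*}
where the second inequality follows from \eqref{stop2} and \eqref{cost} with $Q=R$. Summing over $R$ and using \eqref{packing}, we arrive at \eqref{finite}.

Finally, apply \eqref{finite} to $u_s$ in place of $F$ and let $t_0\to0$, $t_1\to\infty$. By Fatou's lemma, $\int|K[u_s]|\,d\nu\lesssim|F|(\R^d)$. The function $K[u_s]$ is continuous, so \eqref{duality} and Adams' maximal theorem give $\int\M(K[u_s])\,d\nu\lesssim|F|(\R^d)$. As $s\to0$, $K[u_s]\to K[F]$ in $L^1_{\mathrm{loc}}$, whence $\M(K[F])\leq\liminf\M(K[u_s])$. Fatou's lemma now yields Theorem \ref{trace}, and \eqref{duality} yields Theorem \ref{content}.
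\end{proof}

\subsection{Necessity and examples}
The idea behind Theorem \ref{necessity} is that a flat measure can be corrected to a solution at the price of $O(e(a,V))$ in mass per scale, while each scale adds $c(a,V)$ to the potential.

\begin{proof}[Proof of Theorem \ref{necessity}]
Let $|a|=1$, choose coordinates in which $V=\R^k\times\{0\}$, and write $\xi=(\eta,\zeta)$ and $e=e(a,V)$. The Fourier transform $\hat K$ is smooth away from the origin and homogeneous of order $k-d$. Since $K\log2=\int_0^\infty t^{-k}K^0(\cdot/t)\,dt/t$ and $\int_{V^\perp}\widehat{K^0}=\int_VK^0$, polar coordinates give
\begin{align}\label{slice}
\int_{\R^{d-k}}\hat K(0,\zeta)\cdot a\;\psi_0(|\zeta|)\,d\zeta=c(a,V)\log2.
\end{align}
Fix an even real Schwartz function $\chi\neq0$ on $\R^k$ with spectrum in the unit ball. For a large integer $J$, define $f$ and $F$ by
\begin{align*}
\hat f(\eta,\zeta):=\hat\chi(\eta)\sum_{j=3}^{J+2}\psi_0(2^{-j}|\zeta|),\qquad\hat F:=(a-q)\hat f,\qquad q(\xi):=A(\xi)^\dagger A(\xi)a.
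\end{align*}
Here $A^\dagger$ is the Moore--Penrose inverse, which is smooth away from the origin by the constant rank assumption. Thus $F$ is a real Schwartz function and $\A F=0$. The sum in $\hat f$ telescopes, so that $\|f\|_1\lesssim1$.

The coefficients of the polynomial $\zeta\mapsto A(0,\zeta)a$ are $O(e)$. Hence the function $q(2^{-j}\eta,\zeta)$ has $C^{d+1}$ norm $O(e+2^{-j})$ on the set $\{|\eta|\leq1,\ 1/4\leq|\zeta|\leq1\}$. After the substitution $\zeta\mapsto2^j\zeta$, this shows that the $j$th term of $q\hat f$ is the Fourier transform of a function with $L^1$ norm $O(e+2^{-j})$. Therefore $\|F\|_1\lesssim1+Je$. The same substitution and \eqref{slice} give
\begin{align*}
K[F](y,0)&=\sum_{j=3}^{J+2}\iint e^{2\pi iy\cdot\eta}\big(\hat K\cdot(a-q)\big)(2^{-j}\eta,\zeta)\,\hat\chi(\eta)\psi_0(|\zeta|)\;d\eta\,d\zeta\\
&=J\chi(y)\,c(a,V)\log2+O(1+Je).
\end{align*}
Test \eqref{main} with $\nu$ equal to $\Ha^k$ on the unit ball of $V$. Since $K[F]$ is continuous, we get $J|c(a,V)|\lesssim1+Je$, with a constant independent of $a$, $V$, and $J$. Letting $J\to\infty$ proves \eqref{cancel}.
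\end{proof}

\begin{proof}[Proof of Corollary \ref{cycles}]
The symbol of $\partial$ is, up to sign, the contraction $a\mapsto\xi\lrcorner a$ on $k$-vectors. It has constant rank. A non-zero $k$-vector $a$ is a $k$-vector of the orthogonal complement of $\{\xi:\xi\lrcorner a=0\}$. This complement therefore has dimension at least $k$, and \eqref{wave} holds. Write $a=\lambda\vec V+a'$ with $a'$ orthogonal to $\vec V$. In an orthonormal basis adapted to $V$, one sees that $e(a,V)\asymp|a'|$. Hence \eqref{cancel} is equivalent to $c(\vec V,V)=0$ for all $V$, and Theorems \ref{trace} and \ref{necessity} apply. When $k=1$ and $\vec V=\xi$, we have $c(\xi,V)=(K(\xi)+K(-\xi))\cdot\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Here $A(\xi)a=a\xi$, where $a$ is symmetric and $a_{22}+a_{33}=0$. Clearly \eqref{wave} holds with $k=1$. If $w$ is orthogonal to the range of $A(\xi)$, $\xi\neq0$, then $w\otimes\xi+\xi\otimes w$ is a multiple of $\operatorname{diag}(0,1,1)$. Its eigenvalues are $0$ and $w\cdot\xi\pm|w||\xi|$, which forces $w=0$. Thus the rank is constant.

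Let $V=\R v$ with $|v|=1$. By symmetry, $a=\lambda v\otimes v+O(e(a,V))$ for some $\lambda\in\R$. The relation $a_{22}+a_{33}=0$ then gives $|\lambda|(v_2^2+v_3^2)\lesssim e(a,V)$. Consequently $|a_{22}|\lesssim e(a,V)$, and if $e(a,V)=0$, then $a_{12}=0$ as well. For the operator $\I_2F_{ij}$, the quantity $c(a,V)$ is a non-zero constant times $a_{ij}$. Theorem \ref{trace} therefore applies to $\I_2F_{22}$. On the other hand, take
\begin{align*}
v=(\sqrt{1-s^2},s,0),\qquad a=v\otimes v-\frac{s^2}{2}\operatorname{diag}(0,1,1).
\end{align*}
Then $e(a,V)\leq s^2/2$, while $a_{12}=s\sqrt{1-s^2}$. Letting $s\to0$, we see that \eqref{cancel} fails for $\I_2F_{12}$. By Theorem \ref{necessity}, so does the trace inequality.
\end{proof}

\end{document}
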